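\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\ab}{\mathfrak a}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{dof}{Definition}
\begin{document}

\begin{center}
{\LARGE Even spin structures cancel\\[2mm] in the superstring measure}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 0.5cm

\begin{abstract}
The super Mumford isomorphism defines the chiral superstring measure on the
moduli space of super Riemann surfaces of genus $g$. Its sum over the even
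spin structures has been expected to vanish since the 1980s, and is known to
vanish for $g=2$. Treating twistor spinors as odd infinitesimal
automorphisms, we associate a chart of supermoduli space to an Abelian
differential with simple zeros, and compute the measure in it to all orders
in the odd moduli. It follows that, at fixed generic loop momenta, the sum
vanishes pointwise in such a chart for every $g\ge 3$. Our main result is
that the direct image of the summed measure under the super period map
vanishes if and only if $g\le 11$. In particular, for $3\le g\le 11$ the
even spin structures contribute zero to the type II vacuum amplitude, for
every compactly supported cutoff defined by the super period matrices.
\end{abstract}

\section{Introduction to the superstring measure}
This section fixes the notions in which the vanishing problem is posed. The
problem itself and its history are in 1.5, and the results are in 2.4. For
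curves and theta functions we refer to \cite{ACGH}, \cite{F} and \cite{Mu},
for super Riemann surfaces to \cite{W1}, \cite{FKP1} and \cite{FKP2}.
Throughout, $g\ge 3$ and $n:=2g-2$.

\bigskip\noindent
1.1 {\bf Spin curve/theta function.}
A point $m$ of the Teichm\"uller space $\cT$ gives a curve $C=C_m$ with
canonical bundle $K$, cycles $A_i,B_i$, normalized differentials $\omega_i$
and period matrix $\tau$ in the Siegel space $\HH_g$. We put
$\omega_k:=\sum k_i\omega_i$ for $k\in\C^g$. The Abel map from the universal
cover of $C$ to $\C^g$ is denoted by $\ab$.

The half-integer characteristics $\delta$ label the spin bundles $L_\delta$.
On the universal cover we identify all of them with $L_0$, as square roots of
$K$. Let $\Delta\in\C^g$ represent $L_0$, so that
\begin{equation}\label{vanEqu}
\vartheta(\ab(x_1)+\dots+\ab(x_{g-1})-\Delta)=0
\quad\mbox{for all } x_1,\dots,x_{g-1}.
\end{equation}
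We will use Riemann's identity
\begin{equation}\label{RiemannEqu}
\sum_{{\rm all}\ \delta}\ \prod_{l=1}^4\vartheta[\delta](\zeta_l)
=2^g\prod_{\epsilon,\epsilon'=\pm1}\vartheta\Big(
\frac{\zeta_1+\epsilon\zeta_2+\epsilon'\zeta_3+\epsilon\epsilon'\zeta_4}{2}\Big).
\end{equation}
Everywhere else $\delta$ is {\bf even}. The constant
$\vartheta_\delta:=\vartheta[\delta](0)$ vanishes iff $H^0(L_\delta)\ne0$.
Let $\cT^0\subset\cT$ be the connected, dense open set on which no
$\vartheta_\delta$ vanishes. It contains no hyperelliptic curve.

Let $W(x,y)$ be the symmetric bidifferential with singularity
$dx\,dy/(x-y)^2$ and zero $A$-periods. Its $B$-periods are
$2\pi i\,\omega_j(y)$. If $\vartheta_\delta\neq0$, let $S_\delta(x,y)$ be
the Szeg\H o kernel of $L_\delta$; it is skew symmetric with singularity
$\sqrt{dx}\sqrt{dy}/(x-y)$. By \cite[Ch.\ II]{F},
\begin{gather}
\det\big(S_\delta(x_a,y_b)\big)=\frac{\vartheta[\delta]
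\big(\sum\ab(x_a)-\sum\ab(y_b)\big)}{\vartheta_\delta}\cdot
(\mbox{a factor independent of }\delta),\label{Fay1Equ}\\
\vartheta_\delta\,S_\delta(x,y)^2=\vartheta_\delta\,W(x,y)+
\sum_{i,j}\partial_i\partial_j\vartheta[\delta](0)\,\omega_i(x)\omega_j(y).
\label{Fay2Equ}
\end{gather}

A symmetric $g\times g$ matrix $Q$ is regarded as an element of
${\rm Sym}^2H^0(K)$. We write $Q(x,y)=\sum Q_{ij}\omega_i(x)\omega_j(y)$ and
$\langle Q,\tau\rangle=\tr(Q\tau)$. At a non-hyperelliptic curve the map
$\tau:\cT\to\HH_g$ is an immersion. Its conormal space is the space
$I_2(C)=\{Q\,|\,Q(x,x)\equiv0\}$ of quadrics through the canonical curve.

\bigskip\noindent
1.2 {\bf Super Riemann surface/twistor spinor.}
A super Riemann surface is a complex supermanifold $\Sigma$ of dimension
$1|1$ with a distribution which is locally spanned by
$D=\partial_\theta+\theta\partial_z$. For a family of such surfaces we denote
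by $\cO$ the structure sheaf and by $\cK$ the relative Berezinian sheaf. The
vertical vector fields which preserve the distribution form a sheaf
$\cA\cong\cK^{-2}$.

A spin curve $(C,L)$ defines the split surface
$\Sigma(L)=(C,\wedge L=\cO_C+L)$, with $\theta=\sqrt{dz}$. In
\cite{ACDS}, a spinor field acts by interior multiplication as
an odd vector field on the supermanifold of the spinor bundle, and the twistor
equation is the condition for this vector field to be an infinitesimal
automorphism. We need the two-dimensional, superconformal form of this
correspondence, which is classical. For a section $s$ of $L^{-1}$ the twistor
equation is $\bar\partial s=0$, and interior multiplication is
$s\,\partial_\theta$. Subtracting the derivation $f\mapsto s\,df\in L$, we put
\[ X_s:=s\,(\partial_\theta-\theta\partial_z). \]

\begin{prop}\label{twistorProp}
The odd vector field $X_s$ is an infinitesimal automorphism of $\Sigma(L)$ iff
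$s$ is a twistor spinor.
\end{prop}

\noindent
{\bf Proof:} We have $[\partial_{\bar z},X_s]=X_{\partial_{\bar z}s}$ and
$[X_s,D]=\theta\,(\partial_zs)\,D$. $\Box$

\medskip
The $X_s$ and the Lie derivatives along holomorphic vector fields of $C$
identify the sheaf $\cA$ of $\Sigma(L)$ with $K^{-1}+L^{-1}$.

The marked super Riemann surfaces with spin structure $\delta$ have a moduli
space $\mathfrak T_\delta$ of dimension $3g-3|n$ over $\cT$. The
Kodaira--Spencer map identifies its tangent sheaf with $H^1(\cA)$, and Serre
duality identifies its cotangent sheaf with $H^0(\cK^3)$. Here and below,
cohomology is taken along the fibres of the family.

\bigskip\noindent
1.3 {\bf Super period matrix.}
Let $\beta_i\in H^1(C,\Z)$ have zero $A$-periods and $B$-periods
$\delta_{ij}$. Where $\vartheta_\delta\ne0$, the module $H^0(\cO)$ has the
basis $1$ and $H^1(\cO)$ has the basis $\beta_1,\dots,\beta_g$. Hence for
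$p\in\C^g$ there is an even multivalued function on $\Sigma$ with $A$-periods
$p$, unique up to a constant. Its $B$-periods are $\hat\tau p$. The matrix
$\hat\tau=\hat\tau_\delta$ is the {\bf super period matrix}. It is symmetric
and reduces to $\tau$ modulo nilpotents.

\bigskip\noindent
1.4 {\bf Superstring measure.}
Let $\lambda(\cF)$ be the Berezinian of the cohomology of a sheaf $\cF$ on a
family of super Riemann surfaces. If the cohomology is free, then
$\lambda(\cF)=\Ber H^0(\cF)\otimes\Ber H^1(\cF)^{-1}$. The {\bf super Mumford
isomorphism}
\[ \psi:\lambda(\cO)^5\longrightarrow\lambda(\cK^3)\cong\lambda(\cA) \]
is canonical and commutes with base change. We recall its construction from
\cite{V}, see also \cite{FKP2}. Let $\Pi$ denote the change of parity. If
$\cF$ is invertible of rank $1|0$ and $\Gamma$ is an effective relative
divisor, then local generators of $\cF$ give an isomorphism
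$\lambda(\cF|_\Gamma)\cong\lambda(\cO_\Gamma)$, which is independent of their
choice. Therefore multiplication by a meromorphic section $\nu$ of $\Pi\cK$
with divisor $\Gamma_+-\Gamma_-$ gives
\begin{equation}\label{VoronovEqu}
\lambda(\cF\otimes\Pi\cK)\cong\lambda(\cF)\otimes
\lambda(\cO_{\Gamma_+})\otimes\lambda(\cO_{\Gamma_-})^{-1}.
\end{equation}
One applies this to $\cF=\cO,\ \Pi\cK,\ \cK^2$ and uses
$\lambda(\Pi\cF)=\lambda(\cF)^{-1}$ and the Serre duality
$\lambda(\cK)\cong\lambda(\cO)$. The result is $\psi$; it does not depend on
$\nu$.

\begin{dof}
Let $e$ be the generator of $\lambda(\cO)$ given by the bases $1$ and
$(\beta_i)$. The holomorphic Berezin volume form $\Psi_\delta:=\psi(e^5)$ on
$\{\vartheta_\delta\neq0\}\subset\mathfrak T_\delta$ is called the (chiral)
{\bf superstring measure}.
\end{dof}

\noindent
Since $\psi$ is canonical, no relative phases between the $\Psi_\delta$ remain
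to be chosen. The amplitudes are built from products
$F(\hat\tau_\delta)\Psi_\delta$, where $F$ is a function on $\HH_g$.

\medskip\noindent
{\bf Example 1:} The chiral vacuum integrand with loop momenta
$P\in Mat(g,10,\C)$ corresponds to $F(\tau)=\exp\langle\pi iPP^t,\tau\rangle$.

\medskip\noindent
{\bf Example 2:} The {\bf type II integrand} is, up to a constant,
\begin{equation}\label{IIEqu}
\sum_{\delta,\delta'}\det\big(\hat\tau_\delta-\overline{\hat\tau_{\delta'}}\big)^{-5}\,
\Psi_\delta\,\overline{\Psi_{\delta'}}.
\end{equation}
Each term is a Berezin density on
$\mathfrak T_\delta\times\overline{\mathfrak T_{\delta'}}$ along the diagonal
of $\cT\times\overline{\cT}$, and the mapping class group permutes the terms.

\bigskip\noindent
1.5 {\bf Projection/GSO sum.}
A {\bf projection} over an open set $U\subset\cT$ is a holomorphic retraction
$\pi:\mathfrak T_\delta|_U\to U$. In coordinates $(m|\xi)$ with
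$\pi(m|\xi)=m$, integration over its fibres is
$\pi_*(h\,[dm|d\xi])=(\int h\,d\xi)\,dm$, where $\int d\xi$ extracts the
coefficient of $\xi_1\cdots\xi_n$. Any other projection has the form
$\pi'(m|\xi)=m+\eta(m|\xi)$ with $\eta$ nilpotent, and
\begin{equation}\label{changeEqu}
\pi'_*(h\,[dm|d\xi])=\sum_\alpha\frac{(-\partial_m)^\alpha}{\alpha!}
\Big(\int h\,\eta^\alpha\,d\xi\Big)\,dm .
\end{equation}

\begin{dof}
The {\bf GSO sum} associated to projections $\pi_\delta$ over
$U\subset\cT^0$ is the differential operator
\[ u(F):=\sum_\delta\pi_{\delta*}\big(F(\hat\tau_\delta)\,\Psi_\delta\big) \]
from local holomorphic functions on $\HH_g$ to forms of top degree on $U$.
Suppose that $\tau$ embeds $U$, and let $r$ be a holomorphic map from a
neighborhood of $\tau(U)$ to $U$ with $r\circ\tau=id$. The maps
$r\circ\hat\tau_\delta$ are called {\bf period projections}, and their GSO sum
is denoted by $u_r$.
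\end{dof}

\noindent
The operator $u_r$ represents the direct image of $\sum\Psi_\delta$ under the
super period map. The {\bf vanishing problem} asks whether it is zero, and
more generally whether the vacuum integrand vanishes pointwise for suitable
projections. The projections have to be local: by \cite{D-W} and \cite{CDN},
supermoduli space has no global projection for any $g\ge3$.

Physical arguments for the vanishing of the integrated vacuum amplitude are
given in \cite{Ma} and \cite{W2}. In genus two, where $r$ is unique, $u_r=0$
was shown by D'Hoker and Phong \cite{D-P2}; algebro-geometric treatments are
in \cite{W1} and \cite{FKP1}, and the boundary of moduli space is analyzed in
\cite{FKP3}. Genus three is studied in \cite[App.\ C]{W1} and \cite{DFS}. The
vanishing statements of \cite{CDG} and \cite{G} concern an ansatz for the
measure which is not derived from $\psi$. In \cite{FKP1} it is proved that
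(\ref{IIEqu}) has no poles for $g\le11$, and \cite{S} studies a Ward identity
on punctured supermoduli space. We know of no earlier proof or disproof of
$u_r=0$ in any genus $g\ge4$.

Two ingredients of our proof come from the physics literature. The first is
the light-cone description of super Riemann surfaces \cite{B}, in which the
ghosts should cancel two of the ten matter superfields. A path integral
argument for this is given in \cite{ADP}; Prop.\ \ref{measureProp} below is a
holomorphic version, proved for $\psi$. The second is to place the odd moduli
at the zeros of an Abelian differential and then apply Riemann's identity, see
\cite{L-P} and \cite{D-P2}.

\section{Supergeometry associated to an Abelian differential}
2.1 {\bf The family $\Sigma(L,Z)$.}
Let $L=L_\delta$ and let $Z=q_1+\dots+q_n$ consist of distinct points of $C$.
Near each $q_a$ choose a coordinate $z$ centered at $q_a$ and a frame
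$\theta=\sqrt{dz}$ of $L$. Then $s_a:=z^{-1}(dz)^{-1/2}$ is a twistor spinor on
a punctured disc. Let $R$ be the Grassmann algebra with generators
$\xi_1,\dots,\xi_n$. By Prop.\ \ref{twistorProp},
\[ \exp(\xi_aX_{s_a})=1+\xi_aX_{s_a} \]
is a superconformal automorphism over $R$ of the punctured disc. We use it to
reglue the disc: a function with expression $f$ in the {\bf outer chart}
$\Sigma(L)|_{C\setminus Z}$ has the expression $(1+\xi_aX_{s_a})f$ in the
{\bf inner chart} at $q_a$. This defines a family $\Sigma(L,Z)$ of super
Riemann surfaces over $R$.

Letting the data depend holomorphically on $m\in U\subset\cT$, we get a family
over $U\times\C^{0|n}$. At $\xi=0$ the Kodaira--Spencer class of
$\partial/\partial\xi_a$ is $\pm[s_a]\in H^1(L^{-1})$, which pairs with
$t\in H^0(KL)$ to $\pm t(q_a)$. So the family is a chart of
$\mathfrak T_\delta$ iff
\begin{equation}\label{chartEqu} H^0(KL(-Z))=0. \end{equation}

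Now fix $m$. Write $f=x+\theta\chi$ in the outer chart, with coefficients in
$R$ placed on the right. Its inner expression at $q_a$ is
\begin{equation}\label{innerEqu}
(x+\xi_a\chi/z)+\theta\,(\chi+\xi_ax'/z).
\end{equation}
If this is holomorphic, then so are $\xi_ax$ and $\xi_a\chi$. It follows that
(\ref{innerEqu}) is holomorphic iff $x=\sum x_jz^j$ and $\chi=\sum\chi_jz^j$
have at most simple poles and
\[ \mu_a(f):=(x_{-1}+\xi_a\chi_0\,,\ \chi_{-1}+\xi_ax_1)=0. \]
Thus we have an exact sequence
\begin{equation}\label{OEqu}
0\to\cO\to(\cO_C+L)(Z)\otimes R\stackrel{\mu}{\to}R^{n|n}\to0 .
\end{equation}

Assume $\vartheta_\delta\ne0$. Let $S_{ab}$ and $W_{ab}$ be the values of
$S_\delta$ and $W$ at $(q_a,q_b)$ in the chosen frames; for $a=b$ take the
regular parts. Put $\xi={\rm diag}(\xi_a)$ and
\[ N:=\xi S\xi,\qquad N_{ab}=\xi_aS_{ab}\xi_b . \]
The matrix $N$ is symmetric and its entries are even and nilpotent. Let $x^b$
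be a primitive of $-W(\cdot,q_b)$. On
$x=\sum x^bv_b$, $\chi=\sum S_\delta(\cdot,q_b)v'_b$ the map $\mu$ is given by
\begin{equation}\label{MEqu}
\mu(f)=M\binom{v}{v'},\qquad
M=\begin{pmatrix}1&\xi S\\-\xi W&1\end{pmatrix},\qquad \Ber M=\det(1+NW).
\end{equation}
The following is a form of the expansion of $\hat\tau$ found in \cite{D-P1}.

\begin{prop}\label{periodProp}
Let $w$ be the $n\times g$ matrix $(\omega_i(q_a))$. Then
\[ \hat\tau=\tau-2\pi i\;w^t(1+NW)^{-1}Nw . \]
\end{prop}

\noindent
{\bf Proof:} Add $\int\omega_p$ to the function $x$ above. The equation
$\mu(f)=0$ becomes $v+\xi Sv'=0$, $v'+\xi(wp-Wv)=0$. Its solution has
$v=(1+NW)^{-1}Nwp$. The $A$-periods of $f$ are $p$ and its $B$-periods are
$\tau p-2\pi i\,w^tv$. $\Box$

\bigskip\noindent
2.2 {\bf Berezinians of decoupled sheaves.}
We keep $m$ fixed. The regluing at $q_a$ is defined over the subalgebra
$R_a:=\C+\C\xi_a$, whose only even elements are the constants. This will
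determine the dependence of $\psi$ on $\xi$.

\begin{dof}
Let $E$ be a $\Z_2$-graded holomorphic vector bundle on $C$. A graded sheaf
$\cF$ of $R$-modules of meromorphic sections of $E\otimes R$ is called
{\bf decoupled} if
\begin{enumerate}
\item[1)] $E(-\Gamma)\otimes R\subset\cF\subset E(\Gamma)\otimes R$ for some
effective divisor $\Gamma$ on $C$,
\item[2)] the stalk at $q_a$ is obtained by extension of scalars from a free
$R_a$-module of meromorphic germs of $E\otimes R_a$, and all other stalks are
defined over $\C$.
\end{enumerate}
\end{dof}

\noindent
{\bf Example 3:} The sheaves $\cO$, $\cK^j$ and $\cA$ of $\Sigma(L,Z)$, written
in the outer chart, are decoupled. In each case the stalk at $q_a$ is the
image of the stalk for the split family under an operator $1+\xi_aG$, where
$G$ is a differential operator with meromorphic coefficients, defined over
$\C$.

\medskip
An $R_a$-module is free iff multiplication by $\xi_a$ has equal kernel and
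image. So a quotient of two free $R_a$-modules is free. Hence, if
$\cF\subset\cF'$ are decoupled, $H^0(\cF'/\cF)$ is a finite sum of free modules
of finite rank, each defined over one $R_a$ or over $\C$. Choose homogeneous
bases of the summands over these rings. They define a generator of
$\Ber H^0(\cF'/\cF)$, which we call {\bf constant}. It is unique up to
$\C^*$, since the Berezinian of a change of basis is an even unit of $R_a$.
A generator of
\[ \lambda(\cF)=\lambda(E(-\Gamma))\otimes_\C
\Ber H^0\big(\cF/(E(-\Gamma)\otimes R)\big) \]
is called {\bf constant} if it is the product of a nonzero vector and a
constant generator. This does not depend on $\Gamma$. Directly from the
definition, constant generators are preserved by
\begin{enumerate}
\item[i)] the isomorphisms
$\lambda(\cF')\cong\lambda(\cF)\otimes\Ber H^0(\cF'/\cF)$,
\item[ii)] the isomorphisms induced by meromorphic bundle isomorphisms
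$E\to E'$ defined over $\C$.
\end{enumerate}
In the next two lemmas we assume $\vartheta_\delta\ne0$.

\begin{lemma}\label{eLemma}
The generator $\det(1+NW)\,e$ of $\lambda(\cO)$ is constant.
\end{lemma}

\noindent
{\bf Proof:} Let $H$ be the space of pairs $(x,\chi)$, where $x$ is a
multivalued function with zero $A$-periods, $\chi$ is a section of $L$, and
both have at most simple poles on $Z$. It has the basis $1$, $x^b$,
$S_\delta(\cdot,q_b)$. The classes $\beta_i$ span $H^1((\cO_C+L)(Z))$. Hence
the $B$-period map $H\to\C^g$ is a quasi-isomorphic subcomplex of the \v Cech
complex of $(\cO_C+L)(Z)$. By (\ref{OEqu}), the cohomology of $\cO$ is computed
by the complex
\[ H\otimes R\longrightarrow R^g\oplus R^{n|n}, \]
whose second component is $\mu$. By i), the given bases of its two terms
define a constant generator $e_0$. The subcomplex $R\cdot1\to R^g$ has zero
differential and corresponds to the bases $1$ and $(\beta_i)$. The quotient
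complex is the isomorphism $M$ of (\ref{MEqu}). Therefore
$e=\pm(\Ber M)^{-1}e_0$. $\Box$

\begin{lemma}\label{psiLemma}
The isomorphism $\psi:\lambda(\cO)^5\to\lambda(\cA)$ preserves constant
generators.
\end{lemma}

\noindent
{\bf Proof:} We go through the construction in 1.4. Let $\nu_0$ be a
meromorphic section of $L$ with a simple zero at each $q_a$. The odd function
$\theta\nu_0$ satisfies $\mu_a=0$, so it is holomorphic on $\Sigma(L,Z)$ near
$Z$. Take $\nu=D(\theta\nu_0)[dz|d\theta]$. In the outer chart,
multiplication by $\nu$ is multiplication by $\nu_0$, which is of type ii).
The divisors $\Gamma_\pm$ and suitable local generators of the $\cK^j$ are
defined over $R_a$ near $q_a$ and over $\C$ elsewhere. So (\ref{VoronovEqu})
preserves constant generators. The isomorphism $\cA\cong\cK^{-2}$ is also of
type ii).

It remains to consider the Serre duality between $\cF=\cO$ or $\cK^{-2}$ and
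$\cF'=\cK$ or $\cK^3$. It is induced by the residue pairing of meromorphic
germs, for which the stalks of $\cF$ and $\cF'$ are each other's
annihilators. A residue is a contour integral. It can thus be computed in the
outer chart, where the pairing is defined over $\C$. Let
$\cF_-=E(-\Gamma)\otimes R\subset\cF$ and let $\cF'_+\supset\cF'$ be its
annihilator. The long exact cohomology sequences of these two inclusions
consist of free modules and are dual to each other. So, up to sign,
$\lambda(\cF)\cong\lambda(\cF')$ is the product of two isomorphisms. The first
is $\lambda(\cF_-)\cong\lambda(\cF'_+)$ and is defined over $\C$. The second
comes from the pairing of $\cF/\cF_-$ with $\cF'_+/\cF'$, which is a sum of
perfect pairings, each defined over one $R_a$ or over $\C$. Both preserve
constant generators. $\Box$

\medskip\noindent
{\bf Remark:} Lemma \ref{psiLemma} is an elementary instance of the invariance
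of $\psi$ under the Neveu--Schwarz algebra, cf.\ \cite{Mx}.

\medskip
We also need the behavior of $\Psi_\delta$ near $\vartheta_\delta=0$. At
$\xi=0$ the section $e$ is the product of a generator of
$\det R\Gamma(\cO_C)$ and the canonical section of $\det R\Gamma(L)^{-1}$. The
latter has the same divisor as $\vartheta_\delta$. The sequence (\ref{OEqu})
provides constant generators which depend holomorphically on $m$, also where
$\vartheta_\delta=0$, and $\psi$ is an isomorphism everywhere. So Lemma
\ref{eLemma} gives, in any chart satisfying (\ref{chartEqu}),
\begin{equation}\label{unitEqu}
\Psi_\delta=\vartheta_\delta^5\,\det(1+NW)^{-5}\cdot
(\mbox{a holomorphic unit})\cdot[dm|d\xi].
\end{equation}

\bigskip\noindent
2.3 {\bf The measure in the chart of an Abelian differential.}
First we compare the different spin structures at $\xi=0$. The reduction
$\Psi^0_\delta$ of $\Psi_\delta$ is a linear map
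$\det H^0(KL_\delta)\to\det H^0(K^2)$. For generic points $x_1,\dots,x_n$ of
the universal cover of $C$ we define a linear form on $\det H^0(KL_\delta)$ by
the familiar bosonization expression
\begin{equation}\label{PhiEqu}
\Phi_\delta(t_1\wedge\dots\wedge t_n):=
\frac{\vartheta_\delta^5\,\det(t_a(x_b))}
{\vartheta[\delta]\big(\sum\ab(x_b)-2\Delta\big)} .
\end{equation}

\begin{lemma}\label{phaseLemma}
The quotient $\Psi^0_\delta/\Phi_\delta\in\det H^0(K^2)$ is independent of
$\delta$.
\end{lemma}

\noindent
{\bf Proof:} The ratio of $\Phi_\delta/\vartheta_\delta^5$ and
$\Phi_{\delta'}/\vartheta_{\delta'}^5$ is single valued on $C^n$. The divisor
of $\det(t_a(x_b))$ is the sum of the diagonals and of the pull-back of the
theta divisor under $(x_b)\mapsto KL_\delta(-\sum x_b)$. This pull-back is the
divisor of the denominator in (\ref{PhiEqu}). So the ratio is nonzero and
independent of the $x_b$, for every $m\in\cT$. Together with (\ref{unitEqu})
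this shows that
\[ \kappa_{\delta\delta'}:=
(\Psi^0_\delta/\Phi_\delta):(\Psi^0_{\delta'}/\Phi_{\delta'}) \]
is a nowhere vanishing holomorphic function on all of $\cT$.

We claim that it depends only on $(C,L_\delta,L_{\delta'})$ and not on the
marking. It suffices to check this on $\cT^0$. A change of marking multiplies
all $\Psi^0_\delta$ by the same factor, so we must show the same for the
$\Phi_\delta$. We index by the bundles $L=L_\delta$ and put
\[ c_L=\vartheta_\delta^4,\qquad
G_L(\zeta)=\vartheta[\delta](\zeta-2\Delta)/\vartheta_\delta,
\qquad \zeta\in H^0(K)^* . \]
Then $\Phi_\delta=c_L\det(t_a(x_b))/G_L(\sum\ab(x_b))$. By (\ref{RiemannEqu}),
\[ \sum_Lc_LG_L(\zeta)=2^g\,\vartheta(\zeta/2-\Delta)^4, \]
and by Riemann's theorem the divisor of this function does not depend on the
marking. Let $c'_L,G'_L,\Delta'$ belong to a second marking. The quotient of
two of the functions $\vartheta[\delta](\zeta)/\vartheta_\delta$ does not
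depend on the marking either: it equals $1$ at $0$, and its square is a
meromorphic function on the Jacobian with prescribed divisor. Moreover,
$2\Delta-2\Delta'$ is a period. Hence $G'_L=\epsilon_L\gamma\,G_L$ with signs
$\epsilon_L$ and a nowhere vanishing function $\gamma$ independent of $L$.
Now $\sum c'_L\epsilon_LG_L$ and $\sum c_LG_L$ have the same divisor, and their
quotient is periodic for twice the period lattice. So the quotient is
constant. The $G_L$ are linearly independent, since their multipliers differ
by distinct characters. Therefore $c'_L\epsilon_L/c_L$ is independent of $L$,
and so is $(c'_L/G'_L):(c_L/G_L)$. This proves the claim.

Thus the mapping class group permutes the $\kappa_{\delta\delta'}$. Their
elementary symmetric functions are holomorphic on the moduli space of curves,
hence constant, because $g\ge3$. So each $\kappa_{\delta\delta'}$ is constant.
The group $Sp(2g,\Z_2)$ acts doubly transitively on the even characteristics.
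Hence all $\kappa_{\delta\delta'}$ with $\delta\ne\delta'$ have the same value
$\kappa\ne0$. Finally,
$\kappa_{\delta\delta'}\kappa_{\delta'\delta''}=\kappa_{\delta\delta''}$ gives
$\kappa=1$. $\Box$

\medskip
Now let $k\in\C^g$ and let $U\subset\cT^0$ be a small open set on which
$\omega_k$ has simple zeros $q_1,\dots,q_n$. Their sum $Z$ satisfies
(\ref{chartEqu}) for all $\delta$, since $KL_\delta(-Z)\cong L_\delta$. Put
$\rho=\int_{q_n}\omega_k$ and $c_a=\rho(q_a)$, and choose the coordinate at
$q_a$ such that $\rho=c_a+z^2/2$. As $Z$ is canonical, we can lift the $q_a$ to
the universal cover so that
\begin{equation}\label{liftEqu} \ab(q_1)+\dots+\ab(q_n)=2\Delta . \end{equation}
Frames $\sqrt{dz}$ of $L_0$ at these lifts give frames for all $L_\delta$.

\begin{dof}
The families $\Sigma(L_\delta,Z)$ over $U\times\C^{0|n}$ defined by these data
are called the {\bf charts of} $\omega_k$. The GSO sum of their projections
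$(m|\xi)\mapsto m$ is denoted by $u_k$.
\end{dof}

\begin{prop}\label{measureProp}
In the charts of $\omega_k$ we have $\hat\tau k=\tau k$ and
\[ \Psi_\delta=h(m)\,\vartheta_\delta^4\,\det(1+NW)^{-4}\,[dm|d\xi], \]
where the function $h$ is independent of $\delta$ and $\xi$.
\end{prop}

\noindent
{\bf Proof:} The first equation follows from Prop.\ \ref{periodProp} and
$wk=0$. By (\ref{innerEqu}), the function $\rho$ of the outer chart is a
multivalued holomorphic function on $\Sigma(L,Z)$, with inner expression
\begin{equation}\label{rhoEqu} \rho=c_a+z^2/2-\xi_a\theta . \end{equation}
Its periods are $k$ and $b:=\tau k$. Consider $\ell:\cA\to\cO$,
$\ell(X)=X\rho$. In the outer chart this is multiplication by $\pm\omega_k$ on
the two summands of $K^{-1}+L^{-1}$. So $\ell$ is injective and, for fixed
$m$, of type ii). Its cokernel $\mathcal Q$ is supported on $Z$. Reducing
modulo $\xi$, we see that the stalk of $\mathcal Q$ at $q_a$ has the basis
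$1_a,\theta_a$ given by the functions $1,\theta$ of the inner chart. This basis
is defined over $R_a$. We obtain an exact sequence
\begin{equation}\label{KSEqu}
0\to H^0(\cO)\to H^0(\mathcal Q)\to H^1(\cA)\to H^1(\cO)\to0,
\end{equation}
in which $1\mapsto\sum1_a$.

Let $Y$ be a vector field on $U\times\C^{0|n}$. Its Kodaira--Spencer class is
represented by $Y_i-Y_j$, where the $Y_i$ are local lifts preserving the
distribution. Near $q_a$ we take the lift which annihilates the inner
coordinates. For local branches $\rho_i$ of $\rho$ we have
\[ \ell(Y_i-Y_j)=Y_i\rho_i-Y_j\rho_j-Y(\rho_i-\rho_j). \]
So the class of $Y$ has image $\pm\sum Y(b_i)\beta_i$ in $H^1(\cO)$. If
$Y(b)=0$, then by (\ref{rhoEqu}) the class of $Y$ is, up to sign, the image of
$\sum_a(Y(c_a)1_a-Y(\xi_a)\theta_a)\in H^0(\mathcal Q)$. In particular, the
$3g-3$ functions $b_1,\dots,b_g,c_1,\dots,c_{n-1}$ are local coordinates on
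$U$. They are independent of $\delta$, and we may take them as the coordinates
$m$. The coordinate vector fields then form a basis of $H^1(\cA)$ adapted to
(\ref{KSEqu}). This means that, under
$\lambda(\cO)\cong\lambda(\cA)\otimes\Ber H^0(\mathcal Q)$, the generator $e$ is
the product of $[dm|d\xi]$ and a constant generator.

By Lemma \ref{eLemma}, $\det(1+NW)[dm|d\xi]$ is therefore constant. By Lemmas
\ref{eLemma} and \ref{psiLemma}, $\det(1+NW)^5\Psi_\delta$ is constant. Hence
\[ \Psi_\delta=h_\delta(m)\det(1+NW)^{-4}[dm|d\xi]. \]
To find $h_\delta$ we put $\xi=0$. Up to a universal factor, the $d\xi_a$
correspond to the basis of $H^0(KL_\delta)$ with $t_a(q_b)=\delta_{ab}$. Take
$x_b=q_b$ in (\ref{PhiEqu}). By (\ref{liftEqu}) we get
$\Phi_\delta(t_1\wedge\dots\wedge t_n)=\vartheta_\delta^4$. Now Lemma
\ref{phaseLemma} shows that $h_\delta/\vartheta_\delta^4$ is independent of
$\delta$. $\Box$

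\bigskip\noindent
2.4 {\bf Cancellation of the spin structures.}

\begin{dof}
A symmetric matrix $Q$ is called {\bf adapted} to $k\in\C^g\setminus\{0\}$ if
its image in ${\rm Sym}^2(\C^g/\C k)$ has rank at most $8$.
\end{dof}

\noindent
{\bf Example 4:} Let $P$ be a matrix of loop momenta as in Example 1. For any
null vector $v\in\C^{10}$ with $k=Pv\ne0$, the matrix $\pi iPP^t$ is adapted to
$k$. For a given curve and generic $P$ the differential $\omega_k$ has simple
zeros.

\medskip
The answer to the problem of 1.5 consists of two theorems.

\begin{thm}\label{momentaThm}
Let $g\ge3$, and let $\omega_k$ have simple zeros on $U\subset\cT^0$. Then
\[ u_k\big(\exp\langle Q,\cdot\,\rangle\big)=0 \]
for every $Q$ adapted to $k$. In particular, in every genus the chiral vacuum
integrand with generic loop momenta vanishes pointwise after integration over
the odd moduli of the charts of $\omega_k$, $k=Pv$, and summation over the even
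spin structures.
\end{thm}

\begin{thm}\label{mainThm}
Let $g\ge3$ and let $u_r$ be the GSO sum of any period projections over a
nonempty open set $U\subset\cT^0$. Then $u_r=0$ iff $g\le11$.
\end{thm}

\begin{cor}\label{IICor}
Let $3\le g\le11$.
\begin{enumerate}\item[i)] The integral of the type II integrand (\ref{IIEqu}) over the fibres
of any period projections is identically zero.
\item[ii)] Let $\varphi$ be a smooth $Sp(2g,\Z)$-invariant function on $\HH_g$
whose support has compact preimage in the moduli space of curves. Multiply the
terms of (\ref{IIEqu}) by
$\varphi(\hat\tau_\delta,\overline{\hat\tau_{\delta'}})$, defined by Taylor
expansion. The result is smooth, also at the hyperelliptic curves and where
theta constants vanish, and its integral over supermoduli space is zero.
\end{enumerate}
\end{cor}

\noindent
{\bf Remark:} The non-vanishing for $g\ge12$ will be detected by matrices $Q$
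of rank $g$. These do not come from momenta in ten dimensions, so there is no
conflict with Thm.\ \ref{momentaThm}. We do not compare the cutoffs in ii) with
those defined by plumbing parameters at the boundary of moduli space. A change
of regularization can produce boundary terms, see \cite{W2} and \cite{FKP3},
and we make no claim about them.

\begin{lemma}\label{PfLemma}
In the frames of the charts of $\omega_k$ we have, for all
$y_1,\dots,y_n\in\C^8$,
\[ \sum_\delta\vartheta_\delta^4\,\Pf\big(S_\delta(q_a,q_b)\;y_a\cdot y_b\big)=0, \]
where the dot is the standard bilinear form and the diagonal entries are zero.
\end{lemma}

\noindent
{\bf Proof:} The sum is linear in each $y_a$. So we may take the $y_a$ from a
basis $e_1,\dots,e_4,f_1,\dots,f_4$ whose only nonzero products are
$e_l\cdot f_l=1$. Put $I_l=\{a\,|\,y_a=e_l\}$ and $J_l=\{a\,|\,y_a=f_l\}$. The
Pfaffian is zero unless $|I_l|=|J_l|$ for all $l$. In that case it is, up to a
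sign independent of $\delta$, the product of the four determinants
$\det(S_\delta(q_a,q_b))_{a\in I_l,b\in J_l}$. By (\ref{Fay1Equ}) it remains to
prove
\[ \sum_{\delta\ {\rm even}}\ \prod_{l=1}^4\vartheta[\delta](\zeta_l)=0,
\qquad \zeta_l=\sum_{a\in I_l}\ab(q_a)-\sum_{a\in J_l}\ab(q_a). \]
The set $I=\bigcup I_l$ has $g-1$ elements, and (\ref{liftEqu}) gives
$\frac12\sum\zeta_l=\sum_{a\in I}\ab(q_a)-\Delta$. By (\ref{vanEqu}) and
(\ref{RiemannEqu}) the sum over all characteristics vanishes. The same holds
after exchanging $I_1$ and $J_1$. This exchange replaces $\zeta_1$ by
$-\zeta_1$, so it fixes the even terms and changes the sign of the odd ones.
Adding the two equations finishes the proof. $\Box$

\medskip\noindent
{\bf Proof (of Theorem \ref{momentaThm}):} Write
$Q=kk'^t+k'k^t+\frac1{4\pi i}\sum_{l=1}^8p_lp_l^t$. The first two terms pair to
zero with $\hat\tau-\tau$. So Props.\ \ref{periodProp} and \ref{measureProp}
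give
\[ e^{\langle Q,\hat\tau\rangle}\Psi_\delta=
h\,e^{\langle Q,\tau\rangle}\,\vartheta_\delta^4\prod_{l=1}^8
\frac{\exp\big(-\frac12(wp_l)^t(1+NW)^{-1}Nwp_l\big)}{\det(1+NW)^{1/2}}\;[dm|d\xi]. \]
For $y\in\C^n$ we have the Gaussian identity of formal power series in $N$
\[ \frac{\exp\big(-\frac12y^t(1+NW)^{-1}Ny\big)}{\det(1+NW)^{1/2}}
=\exp\Big(\frac12\sum_{a,b}W_{ab}\frac{\partial^2}{\partial y_a\partial y_b}\Big)
\exp\Big(-\frac12y^tNy\Big). \]
Hence the product over $l$ is obtained by applying a linear functional to the
polynomial
\[ \exp\Big(-\frac12\sum_{a\ne b}\xi_a\xi_b\,S_\delta(q_a,q_b)\;y_a\cdot y_b\Big),
\qquad y_1,\dots,y_n\in\C^8 . \]
The functional depends only on $W$ and the $wp_l$, hence neither on $\delta$
nor on $\xi$. The coefficient of $\xi_1\cdots\xi_n$ in the polynomial is
$(-1)^{g-1}\Pf(S_\delta(q_a,q_b)\,y_a\cdot y_b)$. So the theorem follows from
Lemma \ref{PfLemma}. $\Box$

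\medskip
For Thm.\ \ref{mainThm} we need three facts about quadrics. Recall that the
Clifford index of $C$ is the minimum of $\deg A-2h^0(A)+2$ over the line
bundles $A$ with $h^0(A)\ge2$ and $h^1(A)\ge2$.

\begin{lemma}\label{pencilLemma}
Let $C$ have genus $g\ge10$ and Clifford index at least $2$. For each $x\in C$
the map $I_2(C)\to H^0(K(-2x))$, $Q\mapsto Q(x,\cdot)$, is surjective. A general
pencil in $I_2(C)$ has exactly $g$ singular members, each of rank $g-1$.
\end{lemma}

\noindent
{\bf Proof:} By Petri's theorem the ideal of the canonical curve is generated
by quadrics. This gives the first statement. By Bertini's theorem two general
members $Q_1,Q_2$ of $I_2(C)$ meet transversally outside $C$. For fixed $x$,
linear dependence of $Q_1(x,\cdot)$ and $Q_2(x,\cdot)$ is a condition of
codimension $g-3\ge2$. So they also meet transversally along $C$. For a smooth
complete intersection of two quadrics the form $\det(t_1Q_1+t_2Q_2)$ has
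distinct roots \cite[Prop.\ 2.1]{R}, and a simple root has corank one. $\Box$

\begin{lemma}\label{kLemma}
Let $C$ be non-hyperelliptic of genus $10$ or $11$ and let $Q_0$ have rank
$10$. There is a holomorphic map $Q\mapsto k(Q)$, defined near $Q_0$ on the
manifold of symmetric matrices of rank $10$, such that $Q$ is adapted to $k(Q)$
and $\omega_{k(Q)}$ has simple zeros.
\end{lemma}

\noindent
{\bf Proof:} The image $V_Q\subset H^0(K)$ of $Q$ carries the non-degenerate
form inverse to $Q$, and $Q$ is adapted to each of its null vectors. The null
lines form a smooth quadric of dimension $8$, which varies in a holomorphic
fibre bundle. So it suffices to find one null vector in $V=V_{Q_0}$ with simple
zeros. The subspace $V\cap H^0(K(-2x))$ has codimension at least $1$ in $V$ for
all $x$, and codimension $2$ for all but finitely many $x$. The quadric contains
no $\mathbb P^7$. Hence the null lines with a multiple zero form a subset of
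dimension at most $7$. $\Box$

\begin{lemma}\label{nullLemma}
Let $C$ have genus $g\ge12$ and Clifford index at least $4$. Let $L$ be a spin
bundle such that $H^0(L)$ has a basis $\sigma_1,\sigma_2$ without common zero.
Then for general $Q\in I_2(C)$ the bivector
\[ \big(\sigma_1(x)\sigma_2(y)-\sigma_2(x)\sigma_1(y)\big)\,Q(x,y)
\in\wedge^2H^0(KL) \]
is non-degenerate.
\end{lemma}

\noindent
{\bf Proof:} A general $Q$ is invertible by Lemma \ref{pencilLemma}. Our
bivector is the image of the non-degenerate bivector
$(\sigma_1\wedge\sigma_2)\otimes Q$ under the multiplication map
$H^0(L)\otimes H^0(K)\to H^0(KL)$. By the base point free pencil trick, the
kernel of this map is spanned by
$\sigma_1\otimes\sigma_2\sigma_j-\sigma_2\otimes\sigma_1\sigma_j$, $j=1,2$.
Counting dimensions, the map is surjective. So the image is non-degenerate iff
the symplectic form inverse to $(\sigma_1\wedge\sigma_2)\otimes Q$ does not
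vanish on these two vectors. Up to a nonzero factor, its value is
\[ Q^{-1}(\sigma_1^2,\sigma_2^2)-Q^{-1}(\sigma_1\sigma_2,\sigma_1\sigma_2)
=\tr(Q^{-1}Q_L), \]
where $Q_L=\sigma_1^2\vee\sigma_2^2-\sigma_1\sigma_2\vee\sigma_1\sigma_2$ has
rank $3$. Let $V_L\subset H^0(K)$ be the image of $Q_L$.

Suppose that this trace vanishes for all invertible $Q\in I_2(C)$.
Differentiating, we find that $Q^{-1}Q_LQ^{-1}$ annihilates $I_2(C)$. It is
thus a nonzero class in $H^0(K^2)^*=H^1(K^{-1})$ and defines a non-split
extension
\[ 0\to\cO_C\to E\to K\to0 \]
whose coboundary map $H^0(K)\to H^1(\cO_C)$ has rank $3$. So $h^0(E)=g-2$. A
point $x$ is a base point of the kernel of the coboundary map iff
$Q(x,\cdot)\in V_L$. By Lemma \ref{pencilLemma} this is a condition of
codimension at least $g-5\ge2$ on $Q$. Hence for general $Q$ there is no base
point, and $E$ is generated by its sections.

By the theorem of Segre and Nagata \cite{N}, a bundle $E$ of rank two has a
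line subbundle $A$ with $2\deg A\ge\deg E-g$. Here this gives $\deg A\ge5$. The
quotient $KA^{-1}$ is generated by its sections. It is nontrivial, for a
subbundle $A\cong K$ would split the extension. So $h^1(A)=h^0(KA^{-1})\ge2$.
Finally, $h^0(A)+h^1(A)\ge g-2$ and the Riemann--Roch theorem give
$2h^0(A)\ge\deg A-1$. Hence $h^0(A)\ge2$ and $\deg A-2h^0(A)+2\le3$, contrary to
the assumption on $C$. $\Box$

\medskip\noindent
{\bf Proof (of Theorem \ref{mainThm}):} We may shrink $U$. Choose coordinates
$(m,y)$ on $\HH_g$ with $\tau(U)=\{y=0\}$ and $r(m,y)=m$. The functions
$y(\hat\tau_\delta)$ are even and nilpotent, so Taylor expansion gives
\[ u_r(F)=\sum_{|\alpha|\le g-1}u^\alpha(m)\,(\partial_y^\alpha F)(m,0) \]
with holomorphic top forms $u^\alpha$. Put $f(m,Q)=\langle Q,\tau(m)\rangle$ and
\[ e^{-tf}\,u_r\big(\exp\langle tQ,\cdot\,\rangle\big)
=\sum_{j=0}^{g-1}t^j\,U_j(m,Q). \]
We denote by $d$ the exterior derivative in $m$ only. Then $df(m,Q)=0$ iff
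$Q\in I_2(C_m)$.

\smallskip
1) {\it Let $g\le11$, and suppose that $u_r\ne0$.} Let $l\le g-1$ be the order of
$u_r$. Then $U_j=0$ for $j>l$, and $U_l$ is the principal symbol. It involves
only derivatives transverse to $\tau(U)$. So for general $m_0$ it restricts to a
nonzero homogeneous polynomial of degree $l$ on the conormal space
$I_2(C_{m_0})$.

Let $\mathcal H$ be the manifold of all symmetric matrices if $g\le9$, and of
those of rank $10$ if $g=10,11$. We claim that there is a
$Q_0\in I_2(C_{m_0})\cap\mathcal H$ with
\begin{equation}\label{nonzeroEqu} U_l(m_0,Q_0)\ne0 . \end{equation}
For $g\le9$ this is clear, and for $g=10$ a general element of $I_2(C_{m_0})$
has rank $10$ by Lemma \ref{pencilLemma}. For $g=11$ a general pencil has $11$
members of rank $10$, while $U_l$ vanishes on at most $l\le10$ members.

For $Q\in\mathcal H$ near $Q_0$ choose $k(Q)$ as in Lemma \ref{kLemma}. If
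$g\le9$, every $Q$ is adapted to every $k$, and we take a constant $k$ such that
$\omega_k$ has simple zeros. We compute $u_r(\exp\langle tQ,\cdot\,\rangle)$ by
(\ref{changeEqu}) in the charts of $\omega_{k(Q)}$, which depend holomorphically
on $Q$. By Thm.\ \ref{momentaThm} the terms with $\alpha=0$ sum to zero. Each
other term is a derivative in $m$ of $e^{tf}$ times a polynomial in $t$.
Therefore
\begin{equation}\label{exactEqu}
\sum_{j\le l}t^jU_j=(d+t\,df\wedge)\sum_{j\le s}t^jV_j .
\end{equation}
Here the second sum is finite, and the $V_j$ are $(3g-4)$-forms in $m$ whose
coefficients are holomorphic germs on $U\times\mathcal H$ at $(m_0,Q_0)$. From
now on we allow negative powers of $t$.

Near $(m_0,Q_0)$ the set $\{df=0\}$ has codimension $3g-3$ in
$U\times\mathcal H$. Indeed, $I_2(C_m)$ has codimension $3g-3$ in the space of
symmetric matrices, and for $g=11$ it is not contained in the hypersurface
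$\det Q=0$. So the $3g-3$ coefficients of $df$ form a regular sequence, and the
Koszul complex with differential $df\wedge$ is exact below the top degree.

If $s\ge l$, then (\ref{exactEqu}) gives $df\wedge V_s=0$, hence
$V_s=df\wedge V'$. Since $(d+t\,df\wedge)^2=0$, we can subtract
$(d+t\,df\wedge)(t^{s-1}V')$ from $\sum t^jV_j$ and thereby lower $s$. After
finitely many steps $s\le l-1$. Then $U_l=df\wedge V_{l-1}$ vanishes at
$(m_0,Q_0)$, which contradicts (\ref{nonzeroEqu}).

\smallskip
2) {\it Let $g\ge12$.} For $Q\in I_2(C_m)$ and $\pi_\delta=r\circ\hat\tau_\delta$
we have, at the point $m$,
\[ (g-1)!\,U_{g-1}(m,Q)=\sum_\delta\pi_{\delta*}
\big(\langle Q,\hat\tau_\delta-\tau\circ\pi_\delta\rangle^{g-1}\Psi_\delta\big). \]
The right-hand side involves only $\Psi^0_\delta$ and the part of
$\langle Q,\hat\tau_\delta-\tau\circ\pi_\delta\rangle$ which is quadratic in the
odd moduli. Since $df(m,Q)=0$, this part is the same for all projections. So
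the right-hand side is a globally defined holomorphic object on the bundle of
the spaces $I_2(C_m)$ over the connected manifold $\cT^0$. It suffices to show
that it is not identically zero. By Prop.\ \ref{periodProp} and
(\ref{unitEqu}), in charts satisfying (\ref{chartEqu}) it equals
\begin{equation}\label{symbolEqu}
\sum_\delta\gamma_\delta(m)\,\vartheta_\delta^5\,
\Pf\big(S_\delta(q_a,q_b)\,Q(q_a,q_b)\big)\,dm,
\end{equation}
where the $\gamma_\delta$ are holomorphic units, also outside $\cT^0$.

By \cite{T}, the curves with a vanishing even theta constant form a divisor in
moduli space, and its general member has exactly one even spin bundle
$L=L_{\delta_0}$ with sections; moreover $h^0(L)=2$ and $L$ has no base points.
The curves of gonality at most $6$ depend on at most $2g+7<3g-4$ moduli, and
the gonality exceeds the Clifford index by at most $3$ \cite{C-M}. So we can
choose such a member $C$ with Clifford index at least $4$. Take $Q\in I_2(C)$ as
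in Lemma \ref{nullLemma}, and $Z$ satisfying (\ref{chartEqu}) on $C$ for all
$\delta$. Approach $(C,Q)$ by a sequence in the bundle $I_2$ over $\cT^0$.

The terms of (\ref{symbolEqu}) with $\delta\ne\delta_0$ remain bounded. By the
Riemann--Kempf singularity theorem \cite[Ch.\ VI]{ACGH}, on $C$ the Hessian of
$\vartheta[\delta_0]$ at $0$ is a nonzero multiple of $Q_L$. So, by
(\ref{Fay2Equ}), $\vartheta_{\delta_0}S_{\delta_0}^2$ converges locally
uniformly off the diagonal to a nonzero multiple of
\[ 2Q_L(x,y)=\big(\sigma_1(x)\sigma_2(y)-\sigma_2(x)\sigma_1(y)\big)^2 . \]
By Montel's theorem, a subsequence of $\vartheta_{\delta_0}^{1/2}S_{\delta_0}$
converges to a nonzero multiple of
$\sigma_1(x)\sigma_2(y)-\sigma_2(x)\sigma_1(y)$. Evaluation on $Z$ is an
isomorphism $H^0(KL)\to\C^n$ by (\ref{chartEqu}). So Lemma \ref{nullLemma} shows
that the term with $\delta=\delta_0$ has the exact order of magnitude
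\[ |\vartheta_{\delta_0}|^{\,5-(g-1)/2}. \]
For $g\ge12$ this tends to infinity. Hence (\ref{symbolEqu}) is not identically
zero. $\Box$

\medskip\noindent
{\bf Proof (of Corollary \ref{IICor}):} A GSO sum $u$ involves holomorphic
derivatives on $\HH_g$ and its conjugate $\bar u$ involves antiholomorphic
ones. So $u\otimes\bar u$ maps smooth functions on $\HH_g$ to forms of top
degree on the real manifold $U$. The fibre integral in i) is
$(u_r\otimes\bar u_r)(\det(\tau-\bar\tau)^{-5})$, which vanishes by Thm.\
\ref{mainThm}.

For ii), let $U$ be a small neighborhood of an arbitrary point of $\cT$, with
charts satisfying (\ref{chartEqu}) for all $\delta$. By Prop.\ \ref{periodProp}
and (\ref{unitEqu}), every term in the expansion of $F(\hat\tau)\Psi_\delta$
contains the factor $\vartheta_\delta^5$ and at most $g-1\le10$ factors
$S_{ab}$, $a\ne b$. By (\ref{Fay2Equ}), $|\vartheta_\delta|^{1/2}S_{ab}$ is
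locally bounded. So the coefficients of this expansion extend holomorphically
to $U$, in agreement with the regularity theorem of \cite{FKP1}. This proves
smoothness, and the GSO sum $u$ of the charts is a holomorphic differential
operator on all of $U$.

We claim that, after shrinking $U$, $u=d\circ v$ for a holomorphic differential
operator $v$. By (\ref{changeEqu}) and Thm.\ \ref{mainThm} this holds near each
point of $U\cap\cT^0$. The period map has discrete fibres, so we may assume
that $\tau$ is a finite map from $U$ to an open subset of $\HH_g$. The operators
$u$, modulo those of the form $d\circ v$, are the sections of the
$\mathcal D$-module direct image of the canonical sheaf of $U$. Under the
Riemann--Hilbert correspondence this direct image corresponds to
$\tau_*\C_U[3g-3]$. That is an intersection complex, because a finite map is
small; see \cite{K} and \cite[Ch.\ 8]{HTT}. So the direct image has no nonzero
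section with support of dimension less than $3g-3$. The class of $u$ is
supported in $\tau(U\setminus\cT^0)$, and the claim follows.

Choose the neighborhoods $U$ invariant under the automorphism groups of their
central curves. By Torelli's theorem, an invariant partition of unity on
$\HH_g$ writes the integral in ii) as a finite linear combination of integrals
$\int_U(u\otimes\bar u)(G)$, where $G$ is smooth and
$U\cap\tau^{-1}({\rm supp}\,G)$ is compact. Since
$(u\otimes\bar u)(G)=d\big((v\otimes\bar u)(G)\big)$, each of them vanishes by
Stokes' theorem. $\Box$

\end{document}
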